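# SPLITTING PARTITIONS AND MAD FAMILIES OF SIZE $\aleph_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\mathfrak a=\aleph_1$ whenever $\mathfrak b=\aleph_1$ and there are $\aleph_1$ partitions of $\omega$ such that every infinite set is split into infinitely many pieces by one of them. In particular, $\mathfrak d=\aleph_1$ implies $\mathfrak a=\aleph_1$, which answers Roitman's question. So do $\operatorname{non}(\mathcal M)=\aleph_1$ and $\mathfrak b=\operatorname{non}(\mathcal N)=\aleph_1$. We also show that $\mathfrak a_e=\aleph_1$ and $\mathfrak a_p=\aleph_1$ are both equivalent to $\operatorname{non}(\mathcal M)=\aleph_1$.

## 1. Introduction

Recall that $S\subseteq\omega$ *splits* an infinite set $A$ if $A\cap S$ and $A\setminus S$ are infinite, and that $\mathfrak s$ is the least size of a family containing a splitter for every infinite set. Requiring $S$ to have relative density $\rho$ in $A$ gives the numbers $\mathfrak s_\rho$ and their duals $\mathfrak r_\rho$, studied in [BHK+23] and [FKL23].

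The proof in [FKL23, Theorem 5.3] that $\mathfrak r_\rho$ is independent of $\rho$ cuts a set into infinitely many infinite pieces. The cost of doing this for all infinite sets is a cardinal introduced by Raghavan [Rag20]. Say that $x\colon\omega\to\omega$ *fully splits* $A$ if $A\cap x^{-1}(k)$ is infinite for every $k$, and let
$$\mathfrak s(\mathfrak{pr})=\min\{|\mathcal X| : \mathcal X\subseteq\omega^\omega\text{ and }\forall A\in[\omega]^\omega\ \exists x\in\mathcal X\ (x\text{ fully splits }A)\}.$$

We show that this variant of $\mathfrak s$ bears on the almost disjointness number $\mathfrak a$, the least size of an infinite maximal almost disjoint (*mad*) family. The following question goes back to the 1970s.

**Question A** (Roitman). *Does $\mathfrak d=\aleph_1$ imply $\mathfrak a=\aleph_1$?*

Shelah proved the consistency of $\aleph_1=\mathfrak b<\mathfrak a=\mathfrak s$ [She84] and of $\aleph_2=\mathfrak d<\mathfrak a$ [She04]. In the positive direction, $\mathfrak a=\aleph_1$ follows from the guessing principles $\diamondsuit_{\mathfrak d}$ [Hru01] and $\diamondsuit(\mathfrak b)$ [MHD04]. If $\mathfrak d=\aleph_1$, then some mad family is a union of $\aleph_1$ closed sets (see [RS12] and [BR14]). The analogue of Question A at uncountable regular cardinals has a positive answer (see [RS19]).

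A weaker hypothesis was proposed in [BR14]. See [BGHR22] for further discussion and for the case $\operatorname{non}(\mathcal M)=\aleph_1$.

**Question B** (Brendle–Raghavan). *Does $\mathfrak b=\mathfrak s=\aleph_1$ imply $\mathfrak a=\aleph_1$?*

Our main result, Theorem 4.6, is that
$$\mathfrak b=\mathfrak s(\mathfrak{pr})=\aleph_1\quad\text{implies}\quad\mathfrak a=\aleph_1.$$
This answers Question A. It also answers Question B when $\mathfrak s$ is replaced by any of its classical upper bounds $\mathfrak d$, $\operatorname{non}(\mathcal M)$ and $\operatorname{non}(\mathcal N)$. We do not settle Question B for $\mathfrak s$ itself.

Section 2 collects the bounds on $\mathfrak s(\mathfrak{pr})$ and the bookkeeping common to all our constructions.

Section 3 gives a direct answer to Question A. We know of no earlier solution, but the argument is short enough that it may have been noticed elsewhere. It does not yield the main theorem.

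Section 4 proves the main theorem and determines which entries of Cichoń's diagram must be $\aleph_1$ for $\mathfrak a=\aleph_1$ to follow.

Section 5 treats indestructibility under forcing and maximal families of functions and permutations.

## 2. Variants of $\mathfrak s$ and $\mathfrak a$

Our notation follows [Bla10] and [BJ95]. Two sets are *almost disjoint* if their intersection is finite, and "almost all" means "all but finitely many". The intervals of an interval partition are called *blocks*. We write $\mathcal E$ for the $\sigma$-ideal generated by the closed null sets, so $\mathcal E\subseteq\mathcal M\cap\mathcal N$.

The following bounds are standard (compare [Rag20]). We will also use their proofs.

**Fact 2.1.** $\mathfrak s\le\mathfrak s(\mathfrak{pr})\le\min\{\mathfrak d,\operatorname{non}(\mathcal E)\}$.

*Proof.* If $x$ fully splits $A$, then $x^{-1}(0)$ splits $A$.

There are $\mathfrak d$ interval partitions such that every infinite set meets almost all blocks of one of them. Fix a map $\pi\colon\omega\to\omega$ taking each value infinitely often, and give the $n$-th block the value $\pi(n)$. The resulting functions witness $\mathfrak s(\mathfrak{pr})\le\mathfrak d$.

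For $w\in2^{\omega\times\omega}$, let $x_w(v)$ be the least $k$ with $w(v,k)=1$, or $0$ if there is none. For fixed $k$, the events "$k$ is least with $w(v,k)=1$" are clopen, have measure $2^{-k-1}$, and are independent as $v$ varies. Hence, for each infinite $A$, the set of $w$ such that $x_w$ does not fully split $A$ belongs to $\mathcal E$. $\square$

**Definition 2.2.** Identify functions with their graphs. Then $\mathfrak a_e$ and $\mathfrak a_p$ are the least sizes of maximal families of pairwise almost disjoint members of $\omega^\omega$ and of $\operatorname{Sym}(\omega)$, respectively.

We know that $\mathfrak b\le\mathfrak a$ (see [Bla10]) and $\operatorname{non}(\mathcal M)\le\mathfrak a_e,\mathfrak a_p$ (see [BSZ00]).

Each construction below uses an unbounded family $\mathcal U$ of $\aleph_1$ strictly increasing functions, together with a *schedule*. This is a list
$$\langle(\gamma_\eta,h_\eta):\omega\le\eta<\omega_1\rangle$$
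of all pairs in $[\omega,\omega_1)\times\mathcal U$, with repetitions allowed, such that $\gamma_\eta\le\eta$ for every $\eta$.

We also fix bijections $e_\gamma\colon\omega\to\gamma$ for $\omega\le\gamma<\omega_1$. Once sets $A_\xi$ have been defined for all $\xi<\gamma$, we put
$$C(\gamma,f)=\omega\setminus\bigcup_{k\in\omega}\big(A_{e_\gamma(k)}\setminus f(k)\big).$$
This set is almost disjoint from $A_\xi$ for every $\xi<\gamma$.

**Lemma 2.3.** *Suppose $A$ is almost disjoint from $A_\xi$ for all $\xi<\gamma$, and let $u_0,u_1,\dots$ be pairwise disjoint non-empty finite subsets of $A$. Then for some $f\in\mathcal U$, the set $C(\gamma,f)$ contains infinitely many of the $u_n$.*

*Proof.* For each $k$ choose $n_k\ge k$ such that $u_{n_k}$ misses $A_{e_\gamma(l)}$ for all $l<k$. Pick $f\in\mathcal U$ with $f(k)>\max u_{n_k}$ for infinitely many $k$.

For such $k$, the set $u_{n_k}$ misses $A_{e_\gamma(l)}\setminus f(l)$ for every $l$. For $l<k$ this holds by the choice of $n_k$, and for $l\ge k$ because $f$ is increasing. $\square$

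## 3. Roitman's Question

Suppose a set $A$ is almost disjoint from the part of a family built before stage $\gamma$. We can then find a suitable $f$, but the pair $(\gamma,f)$ may be considered only at a much later stage $\eta$. The function $f$ says nothing about the sets built between $\gamma$ and $\eta$. The guessing principles mentioned above remove this delay. We allow the delay instead, and require the intermediate sets to leave room.

**Theorem 3.1.** *If $\mathfrak d=\aleph_1$, then $\mathfrak a=\aleph_1$.*

*Proof.* Choose $\mathcal U$ so that every function is everywhere below one of its members. Fix interval partitions $\Pi_\gamma$, for $\omega\le\gamma<\omega_1$, such that every infinite set meets almost all blocks of one of them. Let $\{A_k:k<\omega\}$ be a partition of $\omega$ into infinite sets.

We define $A_\eta$ for $\eta\ge\omega$, maintaining the following condition:

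$(*)$ If $\gamma\ge\omega$ and $F$ is a finite set of ordinals $\ge\gamma$ at which the construction has been carried out, then infinitely many blocks of $\Pi_\gamma$ miss $\bigcup_{\xi\in F}A_\xi$.

At stage $\eta$, write $\gamma=\gamma_\eta$ and enumerate the sets $A_\xi$ with $\gamma\le\xi<\eta$. By $(*)$ we can choose blocks $J_0<J_1<\cdots$ of $\Pi_\gamma$ such that $J_j$ misses the first $j$ sets in this enumeration.

The gaps between the $J_j$ can be made as long as we like. There are only countably many pairs $(\gamma',F)$ with $\omega\le\gamma'\le\eta$ and $F\subseteq[\gamma',\eta)$ finite. So we can arrange that, for each such pair, the gaps contain infinitely many blocks of $\Pi_{\gamma'}$ that miss $\bigcup_{\xi\in F}A_\xi$. Put
$$A_\eta=C(\gamma,h_\eta)\cap\bigcup_jJ_j.$$
Then $(*)$ is preserved. The set $A_\eta$ is almost disjoint from $A_\xi$ for $\xi<\gamma$ because of $C(\gamma,h_\eta)$, and for $\gamma\le\xi<\eta$ by the choice of the $J_j$.

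Suppose that an infinite set $A$ is almost disjoint from every $A_\xi$. Choose $\gamma$ such that $A$ meets almost all blocks of $\Pi_\gamma$. Then choose $f\in\mathcal U$ such that $A\cap A_{e_\gamma(k)}\subseteq f(k)$ for all $k$, so that $A\subseteq C(\gamma,f)$. If $(\gamma_\eta,h_\eta)=(\gamma,f)$, then $A\cap A_\eta$ meets almost all of the blocks $J_j$ chosen at stage $\eta$. This is a contradiction.

Thus the infinite sets among the $A_\xi$ form a mad family. $\square$

## 4. Mad Families from $\mathfrak b=\mathfrak s(\mathfrak{pr})=\aleph_1$

Without a dominating family, we know only that $A$ meets infinitely many blocks of a given partition, and we cannot tell which ones. We therefore reserve room inside every block, using the values of a fully splitting function.

Assume $\mathfrak b=\mathfrak s(\mathfrak{pr})=\aleph_1$ and fix the following objects.

1. An unbounded, $\le^*$-increasing family $\mathcal U=\{f_\alpha:\alpha<\omega_1\}$ of strictly increasing functions.

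2. Infinite sets $E_\alpha\ni0$, for $\alpha<\omega_1$, such that $E_\beta\subseteq^*E_\alpha$ whenever $\alpha<\beta$, and $b\ge f_\alpha(a)$ whenever $a<b$ belong to $E_\alpha$. These are obtained by taking sufficiently sparse pseudo-intersections.

   The half-open intervals $J^\alpha_0<J^\alpha_1<\cdots$ between consecutive points of $E_\alpha$ are the *$\alpha$-blocks*. If $\alpha<\beta$, then almost every $\alpha$-block is contained in a $\beta$-block. Let $\pi_\alpha(v)=n$ for $v\in J^\alpha_n$.

3. A family $\mathcal X$ witnessing $\mathfrak s(\mathfrak{pr})=\aleph_1$ that is closed under all the maps $x\mapsto x\circ\pi_\alpha$.

4. An enumeration $\mathcal X=\{x_\beta:\beta<\omega_1\}$ in which each member occurs on a stationary set of indices.

The first lemma adapts the way Kamburelis and Węglorz [KW96] combine unbounded and splitting families.

**Lemma 4.1.** *Let $G_i$, for $i\in\omega$, be infinite subsets of $\omega$.*

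(1) *There are $\alpha<\omega_1$ and an infinite set $H$ such that, for each $i$, the block $J^\alpha_n$ meets $G_i$ for almost all $n\in H$.*

(2) *Some member of $\mathcal X$ fully splits every $G_i$.*

*Proof.* (1): Take an increasing $h$ such that $[a,h(a))$ meets $G_0,\dots,G_a$ for every $a$. Choose $\alpha$ with $f_\alpha\not\le^*h\circ h$. Let $H$ be the set of indices of those $\alpha$-blocks $[a,b)$ for which $b\ge h(a)$. It suffices to show that $H$ is infinite.

Otherwise, let $v$ be large, and let $[a,b)$ and $[b,c)$ be consecutive $\alpha$-blocks with $v\in[a,b)$. Then
$$f_\alpha(v)\le f_\alpha(b)\le c<h(b)\le h(h(a))\le h(h(v)),$$
contrary to the choice of $\alpha$.

(2): If $x\in\mathcal X$ fully splits $H$, then $x\circ\pi_\alpha$ fully splits every $G_i$. $\square$

**Definition 4.2.** A set $N\subseteq\omega$ is *$\beta$-small* if there is $w\in\omega$ such that, for every $m\in\omega$,
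$$\big|x_\beta[N\cap J^\beta_n]\cap m\big|\le w\quad\text{for almost all }n.$$

An *offer* is a triple $(\beta,B,r)$ in which $\beta<\omega_1$, the set $B\subseteq\omega$ is $\alpha$-small for every $\alpha<\beta$, and $r\colon\omega\to\omega\setminus\{0\}$ tends to infinity. The offer *fits* a set $A$ if
$$x_\beta[A\cap B\cap J^\beta_n]\supseteq\{0,\dots,r(n)-1\}\quad\text{for infinitely many }n.$$

The $\beta$-small sets are closed under subsets and finite unions. The next lemma says that countably many of them still leave room in the $\beta$-blocks.

**Lemma 4.3.** *Let $N_j$, for $j\in\omega$, be $\beta$-small, and let $r\colon\omega\to\omega\setminus\{0\}$ tend to infinity. Then there are $k_n<r(n)$ such that*
$$R=\bigcup_n\big(J^\beta_n\cap x_\beta^{-1}(k_n)\big)$$
*is almost disjoint from every $N_j$. Moreover, $R$ is $\beta$-small.*

*Proof.* Let $j(n)$ be the largest $j\le n$ for which some $k<r(n)$ lies outside
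$$x_\beta\big[(N_0\cup\dots\cup N_{j-1})\cap J^\beta_n\big],$$
and let $k_n$ be such a $k$.

Fix $j$, and let $w$ witness that $N_0\cup\dots\cup N_{j-1}$ is $\beta$-small. For almost all $n$, we have $n\ge j$ and $r(n)>w$, and one of the values $0,\dots,w$ is missing from the displayed set. Hence $j(n)\to\infty$, which proves almost disjointness.

The set $R$ is $\beta$-small with witness $1$. $\square$

To produce offers, we first deal with finitely many earlier indices at a time. Let $F\subseteq\omega_1$ be finite and non-empty, and let $m\ge1$. The *$F$-blocks* are the blocks determined by the infinite set $\bigcap_{\alpha\in F}E_\alpha$. For $\alpha\in F$, every $\alpha$-block is contained in an $F$-block.

The *type* of $v\in\omega$ is
$$\operatorname{tp}_{F,m}(v)=\langle\min\{x_\alpha(v),m\}:\alpha\in F\rangle\in(m+1)^F.$$
Fix a surjection $t_{F,m}\colon\omega\to(m+1)^F$. For $\xi<\omega_1$, define
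$$Y(F,m,\xi)=\bigcup_n\{v\text{ in the }n\text{-th }F\text{-block}:\operatorname{tp}_{F,m}(v)=t_{F,m}(x_\xi(n))\}.$$

**Lemma 4.4.** *The following statements hold.*

(1) *If $\alpha\in F$ and $J$ is an $\alpha$-block, then $x_\alpha$ takes at most one value below $m$ on $Y(F,m,\xi)\cap J$.*

(2) *Given infinite sets $D_0,\dots,D_{m-1}$, there are $\xi,\alpha<\omega_1$ such that infinitely many $\alpha$-blocks meet all the sets $D_k\cap Y(F,m,\xi)$, $k<m$.*

*Proof.* (1): All points of $Y(F,m,\xi)\cap J$ have the same type.

(2): For each $k<m$, choose a type that occurs infinitely often in $D_k$. Let $G_k$ be the set of indices of the $F$-blocks that contain a point of $D_k$ of that type. By Lemma 4.1(2), some $x_\xi$ fully splits all the $G_k$. Then every $D_k\cap Y(F,m,\xi)$ is infinite, and Lemma 4.1(1) provides $\alpha$. $\square$

**Lemma 4.5.** *There is a family of at most $\aleph_1$ offers such that every infinite set is fitted by one of them.*

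*Proof.* For each infinite $\beta<\omega_1$, fix non-empty finite sets $F^\beta_1\subseteq F^\beta_2\subseteq\cdots$ with union $\beta$. Also fix a bijection between $\omega$ and $(\omega\setminus\{0\})\times\beta$.

We associate an offer with each such $\beta$, each $z\in\mathcal X$ and each $f\in\mathcal U$. Using the bijection, read $z(n)$ as a pair $(m_n,\xi_n)$. Call $n$ *active* if $n\le f(m_n)$, and put
$$B=\bigcup_{n\text{ active}}\big(J^\beta_n\cap Y(F^\beta_{m_n},m_n,\xi_n)\big),\qquad
r(n)=\begin{cases}m_n&\text{if $n$ is active,}\\ n+1&\text{otherwise.}\end{cases}$$
For each $m$, only finitely many active $n$ satisfy $m_n=m$. Thus $r$ tends to infinity.

Let $\alpha<\beta$ and $m\in\omega$. Almost every $\alpha$-block $J$ is contained in a block $J^\beta_n$ for which either $n$ is inactive, or $m_n\ge m$ and $\alpha\in F^\beta_{m_n}$. By Lemma 4.4(1), $x_\alpha$ then takes at most one value below $m$ on $B\cap J$. So $B$ is $\alpha$-small, and $(\beta,B,r)$ is an offer.

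Now let $A$ be infinite. Choose $x\in\mathcal X$ that fully splits $A$, and put $D_k=A\cap x^{-1}(k)$. For all $F$ and $m$, apply Lemma 4.4(2) to $D_0,\dots,D_{m-1}$, obtaining ordinals $\xi(F,m)$ and $\alpha(F,m)$.

The set of infinite $\beta$ such that $\xi(F,m),\alpha(F,m)<\beta$ for all $F\subseteq\beta$ and all $m$ contains a club. By stationarity, we can choose such a $\beta$ with $x_\beta=x$.

For $m\ge1$, let $\zeta_m=\xi(F^\beta_m,m)$ and
$$G_m=\{n:J^\beta_n\text{ meets }D_k\cap Y(F^\beta_m,m,\zeta_m)\text{ for every }k<m\}.$$
Each $G_m$ is infinite, because almost every $\alpha(F^\beta_m,m)$-block lies inside a $\beta$-block.

By Lemma 4.1(2), some $z\in\mathcal X$ fully splits every $G_m$. For each $m$, choose $n(m)\in G_m$ such that $z(n(m))$ codes $(m,\zeta_m)$. The numbers $n(m)$ are pairwise distinct. Finally, choose $f\in\mathcal U$ with $f(m)\ge n(m)$ for infinitely many $m$.

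Consider the offer associated with $\beta$, $z$ and $f$. For infinitely many $m$, the number $n(m)$ is active, $r(n(m))=m$, and $A\cap B\cap J^\beta_{n(m)}$ meets $D_k$ for every $k<m$. Since $x_\beta=x$, this offer fits $A$. $\square$

**Theorem 4.6.** *If $\mathfrak b=\mathfrak s(\mathfrak{pr})=\aleph_1$, then $\mathfrak a=\aleph_1$.*

*Proof.* List the offers from Lemma 4.5 as $(\beta_\gamma,B_\gamma,r_\gamma)$ for $\omega\le\gamma<\omega_1$. Fix a schedule and write $\beta(\eta)=\beta_{\gamma_\eta}$. Let $\{A_k:k<\omega\}$ be a partition of $\omega$ into infinite sets.

At stage $\eta\ge\omega$, apply Lemma 4.3 to $\beta(\eta)$, the function $r_{\gamma_\eta}$, and all the $\beta(\eta)$-small members of the countable family
$$\{B_\gamma:\omega\le\gamma\le\eta\}\cup\{R_\xi:\omega\le\xi<\eta\}.$$
Call the resulting set $R_\eta$, and put
$$A_\eta=B_{\gamma_\eta}\cap C(\gamma_\eta,h_\eta)\cap R_\eta.$$

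We first show that $A_\xi\cap A_\eta$ is finite whenever $\xi<\eta$ and $\eta\ge\omega$. If $\xi<\gamma_\eta$, this is ensured by $C(\gamma_\eta,h_\eta)$. If $\gamma_\eta\le\xi<\eta$, there are three cases.

*Case 1:* $\beta(\xi)=\beta(\eta)$. Then $R_\xi$ is $\beta(\eta)$-small, so $R_\eta$ is almost disjoint from $R_\xi\supseteq A_\xi$.

*Case 2:* $\beta(\xi)>\beta(\eta)$. By the definition of an offer, $B_{\gamma_\xi}$ is $\beta(\eta)$-small. Since $\gamma_\xi\le\xi<\eta$, the set $R_\eta$ is almost disjoint from $B_{\gamma_\xi}\supseteq A_\xi$.

*Case 3:* $\beta(\xi)<\beta(\eta)$. Now $B_{\gamma_\eta}$ is $\beta(\xi)$-small. Since $\gamma_\eta\le\xi$, the set $R_\xi$ was chosen almost disjoint from $B_{\gamma_\eta}\supseteq A_\eta$.

For maximality, suppose that an infinite set $A$ is almost disjoint from every $A_\xi$. Choose $\gamma$ such that $(\beta_\gamma,B_\gamma,r_\gamma)$ fits $A$, and write $\beta=\beta_\gamma$. For infinitely many $n$, the set
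$$u_n=A\cap B_\gamma\cap J^\beta_n$$
meets $x_\beta^{-1}(k)$ for every $k<r_\gamma(n)$. By Lemma 2.3, there is $f\in\mathcal U$ such that infinitely many of these sets $u_n$ are contained in $C(\gamma,f)$.

Take $\eta$ with $(\gamma_\eta,h_\eta)=(\gamma,f)$. For every $n$ we have
$$R_\eta\cap J^\beta_n=J^\beta_n\cap x_\beta^{-1}(k_n)\quad\text{for some }k_n<r_\gamma(n).$$
Thus $A_\eta$ meets infinitely many of the $u_n$, a contradiction.

The infinite sets among the $A_\xi$ therefore form a mad family of size $\aleph_1$. $\square$

**Corollary 4.7.** *Each of the following implies $\mathfrak a=\aleph_1$:*

(1) $\mathfrak d=\aleph_1$, *and hence also* $\mathfrak i=\aleph_1$;

(2) $\operatorname{non}(\mathcal M)=\aleph_1$;

(3) $\mathfrak b=\operatorname{non}(\mathcal E)=\aleph_1$, *and hence also* $\mathfrak b=\operatorname{non}(\mathcal N)=\aleph_1$.

*Proof.* Combine Theorem 4.6 and Fact 2.1 with $\mathfrak b\le\mathfrak d\le\mathfrak i$ and $\mathfrak b\le\operatorname{non}(\mathcal M)$. $\square$

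In particular, $\mathfrak a=\aleph_1<\mathfrak s_{1/2}$ holds in both models of [FKL23, Section 4]. For Cichoń's diagram, the corollary is best possible.

**Corollary 4.8.** *Assume that ZFC is consistent, and let $\mathcal C$ be a subset of the ten cardinals in Cichoń's diagram. ZFC proves "if all members of $\mathcal C$ equal $\aleph_1$, then $\mathfrak a=\aleph_1$" exactly when $\mathcal C$ contains one of $\mathfrak d$, $\operatorname{non}(\mathcal M)$, $\operatorname{cof}(\mathcal M)$, $\operatorname{cof}(\mathcal N)$, or contains both $\mathfrak b$ and $\operatorname{non}(\mathcal N)$.*

*Proof.* Sufficiency follows from Corollary 4.7. Otherwise, $\mathcal C$ is contained in
$$\{\operatorname{add}(\mathcal N),\operatorname{add}(\mathcal M),\operatorname{cov}(\mathcal N),\operatorname{cov}(\mathcal M),\mathfrak x\},$$
where $\mathfrak x$ is either $\operatorname{non}(\mathcal N)$ or $\mathfrak b$.

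In the first case, use the Laver model, where these five cardinals equal $\aleph_1$ and $\mathfrak b=\mathfrak a=\aleph_2$ (see [BJ95]). In the second case, all five are at most $\mathfrak u$, and $\mathfrak u=\aleph_1<\mathfrak a$ is consistent by [GK21]. $\square$

## 5. Further Consequences: Indestructibility, $\mathfrak a_e$ and $\mathfrak a_p$

The maximality proof in section 4 remains valid in any extension that has the following three properties:

- stationary subsets of $\omega_1$ are preserved;
- $\mathcal U$ is still unbounded;
- every infinite set is still fully split by a member of $\mathcal X$.

Indeed, the offers and the sets $A_\xi$ are fixed in the ground model. Lemmas 2.3, 4.1, 4.4 and 4.5 can then be applied in the extension.

**Theorem 5.1.** *The following statements hold.*

(1) *If $\mathfrak b=\mathfrak s(\mathfrak{pr})=\aleph_1$, there is a Cohen-indestructible mad family of size $\aleph_1$.*

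(2) *Under CH, there is a mad family that remains maximal after every proper forcing that is $\omega^\omega$-bounding, or keeps the ground model reals non-meagre, or keeps them both unbounded and non-null.*

*Proof.* (1): Cohen forcing preserves stationary sets and the unboundedness of $\le^*$-increasing $\omega_1$-sequences. Let $\dot A$ be a name for an infinite set. For each of the countably many conditions $p$, the set
$$G_p=\{v:\text{some extension of }p\text{ forces }v\in\dot A\}$$
is infinite. By Lemma 4.1(2), some $x\in\mathcal X$ fully splits every $G_p$. By density, $x$ is forced to fully split $\dot A$.

(2): Carry out the construction with $\mathcal X=\omega^\omega$ and with $\mathcal U$ dominating. None of the listed forcings adds a dominating real, so $\mathcal U$ stays unbounded. By the proof of Fact 2.1, $\mathcal X$ retains its splitting property. Properness preserves stationary sets. $\square$

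For functions and permutations, the method gives an exact characterisation.

**Theorem 5.2.** *The statements $\operatorname{non}(\mathcal M)=\aleph_1$, $\mathfrak a_e=\aleph_1$ and $\mathfrak a_p=\aleph_1$ are equivalent.*

*Proof.* In view of the lower bounds recalled in section 2, assume $\operatorname{non}(\mathcal M)=\aleph_1$. Let $\mathcal P$ be $\omega^\omega$ or $\operatorname{Sym}(\omega)$. A *partial map* means a partial function in the first case and a partial injection in the second. We apply Lemma 2.3 to subsets of $\omega\times\omega$ through a fixed bijection with $\omega$.

A *pattern* is a sequence $\sigma=\langle s_n\rangle$ of pairwise disjoint subsets of $\omega\times\omega$ such that $|s_n|=2^n$ and $\bigcup_ns_n$ is a partial map. Call $N$ *$\sigma$-thin* if $|N\cap s_n|/2^n\to0$.

The patterns form a perfect Polish space. For each $g\in\mathcal P$, comeagre many patterns satisfy $s_n\subseteq g$ for infinitely many $n$. We can therefore fix patterns $\sigma^\gamma=\langle s^\gamma_n\rangle$, for $\omega\le\gamma<\omega_1$, such that every $g\in\mathcal P$ contains infinitely many terms of one of them.

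Since $\mathfrak b=\aleph_1$, we can also fix $\mathcal U$ and a schedule. Start with pairwise almost disjoint $g_k\in\mathcal P$ for $k<\omega$. We construct $g_\eta\in\mathcal P$ so that $g_\eta$ is $\sigma^{\gamma'}$-thin whenever $\omega\le\gamma'\le\eta$. The $g_\xi$ play the role of the $A_\xi$ in the definition of $C(\gamma,f)$.

At stage $\eta$, write $\gamma=\gamma_\eta$. The functions $g_\xi$ with $\gamma\le\xi<\eta$ are all $\sigma^\gamma$-thin. Removing a sufficiently slowly growing number of them from $s^\gamma_n$, we obtain sets $t_n\subseteq s^\gamma_n$ such that $|t_n|\ge2^{n-1}$ and $\bigcup_nt_n$ is almost disjoint from each of them. Choose $v_n\in t_n$ uniformly and independently at random, and put $R=\{v_n:n\in\omega\}$.

We claim that $R$ is almost surely thin for any given pattern $\langle s'_k\rangle$. The random variable $|R\cap s'_k|$ is a sum of independent indicators, with mean
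$$\mu_k=\sum_n\frac{|t_n\cap s'_k|}{|t_n|}$$
and variance at most $\mu_k\le2^k$. For fixed $n_0$ and all large $k$, the set $s'_k$ misses every $t_n$ with $n<n_0$, so $\mu_k\le2^{k+1-n_0}$. Hence $\mu_k/2^k\to0$.

By Chebyshev's inequality, $|R\cap s'_k|>\mu_k+2^{3k/4}$ has probability at most $2^{-k/2}$. The claim now follows from the Borel–Cantelli lemma. Fix a choice of $R$ that is $\sigma^{\gamma'}$-thin for all $\omega\le\gamma'\le\eta$.

Extend the partial map $R\cap C(\gamma,h_\eta)$ to some $g_\eta\in\mathcal P$ in such a way that the set of added pairs is almost disjoint from each of the countably many partial maps
$$g_\xi\quad(\xi<\eta),\qquad\bigcup_ns^{\gamma'}_n\quad(\omega\le\gamma'\le\eta).$$
To do this, add one pair at a time, avoiding the first $j$ of these maps at step $j$. For permutations, alternate between domain and range. This is possible because the domain and the range of $R$ are then co-infinite.

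The function $g_\eta$ is almost disjoint from all its predecessors and has the required thinness.

Suppose that $g\in\mathcal P$ is almost disjoint from every $g_\xi$. Choose $\gamma$ with $s^\gamma_n\subseteq g$ for infinitely many $n$. By Lemma 2.3, for some $f\in\mathcal U$ infinitely many of these sets $s^\gamma_n$ lie in $C(\gamma,f)$. If $(\gamma_\eta,h_\eta)=(\gamma,f)$, then $v_n\in g\cap g_\eta$ for all those $n$, a contradiction. $\square$

By Theorem 4.6, a positive answer to the first part of the next question would settle Question B. A positive answer to the second part would settle its analogue for the bisecting number.

**Question C.** *Does $\mathfrak b=\mathfrak s=\aleph_1$ imply $\mathfrak s(\mathfrak{pr})=\aleph_1$? Does $\mathfrak b=\mathfrak s_{1/2}=\aleph_1$ imply it?*
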